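# Pointed Hopf algebras of polynomial growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be a finitely generated pointed Hopf algebra of finite Gelfand–Kirillov dimension over an algebraically closed field of any characteristic. Assume that its group of group-likes is abelian or torsion-free, as happens whenever $H$ is connected or a domain. We prove a structure theorem for $H$. It implies that $H$ is noetherian and Artin–Schelter Gorenstein, and that its GK-dimension is an integer. The main step shows that a Nichols algebra of diagonal type with finite GK-dimension has a finite root system. That statement was known in characteristic zero by a computer-assisted case analysis. Our proof uses no classification and works in every characteristic.

## 1. Introduction

Throughout, $k$ is an algebraically closed field of arbitrary characteristic, and *affine* means finitely generated.

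Wang, Zhang and Zhuang [WZZ] classified the connected Hopf algebras of GK-dimension four in characteristic zero, as part of the programme of classifying Hopf algebras of finite GK-dimension. Their work rests on Zhuang's theorem [Zh] that, in characteristic zero, a connected Hopf algebra of finite GK-dimension is a filtered deformation of a polynomial ring. Over $\mathbb C$, Etingof and Gelaki [EG] parametrized all connected Hopf algebras by Poisson prounipotent groups.

With nontrivial group-likes, or in positive characteristic, the programme has lacked such a structure theorem. For an affine Hopf algebra $H$ of finite GK-dimension, the following questions have remained open.

1. Is $\operatorname{GKdim}H$ an integer? (Zhuang; see [BGi, Question F].)
2. Is $H$ noetherian? ([BGi, Question G].)
3. If $H$ is noetherian, is it Artin–Schelter Gorenstein? (The Brown–Goodearl conjecture; see [Br].)
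4. If $H$ is pointed and $\operatorname{char}k=0$, is the graded algebra of its coradical filtration affine, with finite-dimensional infinitesimal braiding? (Wang–Zhang–Zhuang; see [BGi, Question J].)

**Previous results.** In characteristic zero the answers are positive for cocommutative Hopf algebras, by Gromov's theorem, and for connected ones [Zh]. They are also positive for the pointed domains with abelian group and generic diagonal braiding classified in [AS2, AA]. Restricted enveloping algebras of polynomial growth were described in [PP].

The best general result I know on Question 2 for pointed Hopf algebras is due to Andruskiewitsch, Heckenberger and Vendramin [AHV]. They prove that $H$ is noetherian under all of the following assumptions:

- $\operatorname{char}k=0$;
- the diagram of $H$ is affine, which is what Question 4 asks;
- the infinitesimal braiding is diagonal;
- no component of its Dynkin diagram is a single vertex labelled $\pm1$, or is of Cartan type $A$ or $D$ at $q=-1$.

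Their proof relies on the theorem of Angiono and García Iglesias discussed after Theorem B.

### Results

A *quantum complete intersection* is an algebra
$$k\langle y_1,\dots,y_m\rangle\big/\big(y_iy_j-p_{ij}y_jy_i\ (i<j),\quad y_i^{h_i}\ (h_i<\infty)\big),$$
with $p_{ij}\in k^\times$ and $2\le h_i\le\infty$. Its *dimension* is the number of infinite $h_i$. A graded algebra *degenerates* to another if the second arises from the first by finitely many passages to an associated graded algebra (§2.1).

Let $H$ be pointed, with group of group-likes $G$. Let $G_0$ be the subgroup generated by those $g\in G$ for which some $x\notin kG$ satisfies $\Delta x=x\otimes1+g\otimes x$. Our hypothesis is:

$$G_0\text{ is abelian or torsion-free.}\tag{$*$}$$

It holds if $G$ is abelian, and in particular if $H$ is connected. It also holds if $H$ is a domain, since $G$ is then torsion-free.

**Theorem A.** *Let $H$ be a pointed Hopf algebra satisfying $(*)$. Then $\operatorname{GKdim}H\in\mathbb N\cup\{\infty\}$, and the following are equivalent.*

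- (i) *$H$ is affine and has finite GK-dimension.*
- (ii) *$G$ is finitely generated and virtually nilpotent, and $H$ has an exhaustive bialgebra filtration with $F_0H=kG$ and $\operatorname{gr}_FH=R\#kG$, where $R$ degenerates to a quantum complete intersection.*

*Assume these hold. Let $d$ be the dimension of that quantum complete intersection, $e(G)$ the degree of growth of $G$, and $h(G)$ its Hirsch length. Then:*

- (a) *$H$ is left and right noetherian, and $\operatorname{GKdim}H=d+e(G)$.*
- (b) *$H$ is Auslander–Gorenstein and Artin–Schelter Gorenstein, of injective dimension $d+h(G)$.*
- (c) *If $\operatorname{char}k=0$, the diagram of $H$ is affine. So the graded algebra of the coradical filtration is affine, and the infinitesimal braiding is finite-dimensional.*

Thus Questions 1–4 all have positive answers for pointed Hopf algebras satisfying $(*)$. Part (c) fails in characteristic $p$ already for $k[x]$ [Zh]. Theorem A is deduced from two results on braided Hopf algebras.

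**Theorem B.** *In any characteristic, the Nichols algebra of a finite-dimensional braided vector space of diagonal type has finite GK-dimension if and only if its root system is finite.*

In characteristic zero this was conjectured in [AAH1], proved in rank two in [AAH2], and proved in general by Angiono and García Iglesias [AG]. Their proof uses Heckenberger's classification [He2] and GAP computations. To my knowledge Theorem B is new in positive characteristic.

**Theorem C.** *Let $R$ be an affine connected graded Hopf algebra in the category of Yetter–Drinfeld modules over an abelian group, with $\operatorname{GKdim}R<\infty$. Then $R$ degenerates to a quantum complete intersection. If $\operatorname{char}k=0$, it also degenerates, as a braided Hopf algebra, to a Nichols algebra of diagonal type with finite root system.*

The group need not act semisimply. For abelian groups, Theorem C proves the implication "affine and of finite GK-dimension $\Rightarrow$ noetherian" of [AHV, Conjecture 5].

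We do not treat the case where $G_0$ is nonabelian and has torsion, and we do not classify the deformations occurring in Theorem A.

The main new tool is in §3. We evaluate a twisted trace on two different PBW degenerations of the same algebra. The two results disagree unless further roots exist.

## 2. Preliminaries

### 2.1. Degenerations

Let $R$ be a connected $\mathbb N$-graded algebra with finite-dimensional components $R_n$. An *elementary degeneration* of $R$ is $\operatorname{gr}_FR$, where $F$ is an increasing $\mathbb Z$-indexed algebra filtration by graded subspaces which runs from $0$ to $R_n$ in finitely many steps on each $R_n$. A *degeneration* is a finite sequence of elementary ones. It is a *Hopf degeneration* if each filtration also respects the braiding and the coproduct. A filtration indexed by the lexicographically ordered group $\mathbb Z^r$ amounts to $r$ elementary steps.

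**Lemma 2.1.** *Suppose $R$ degenerates to a quantum complete intersection of dimension $d$. Then $R$ is affine and noetherian, and $\dim R_{\le n}\asymp n^d$. It is Auslander–Gorenstein of injective dimension $d$. On both sides, $\operatorname{Ext}^i_R(k,R)$ is one-dimensional for $i=d$ and zero otherwise.*

*Proof.* A quantum complete intersection is a skew polynomial ring modulo a regular sequence of normal elements, so it has these properties [Le]. Suppose $\operatorname{gr}_FR$ has them. Since it is affine, we can add a multiple of the degree to the filtration index to make $F$ positive, without changing $\operatorname{gr}_FR$. The properties then lift by [MR, 1.6.9] and [Bj], using the spectral sequence from $\operatorname{Ext}_{\operatorname{gr}R}(k,\operatorname{gr}R)$ to $\operatorname{Ext}_R(k,R)$. ∎

The next lemma is a variant of a familiar growth argument; compare [Ro, AAH1].

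**Lemma 2.2.** *Let $R$ be a connected Hopf algebra in Yetter–Drinfeld modules over any group $G$. Let $v_1,\dots,v_r$ be linearly independent, $G$-homogeneous primitive elements. Then the $2^r$ products $v_{i_1}\cdots v_{i_s}$ with $i_1<\dots<i_s$ are linearly independent.*

*Proof.* Passing to the graded algebra of the coradical filtration, we may assume that $R$ is graded and that all $v_i$ lie in $R_1$. Let $K$ be the span of the products not involving $v_r$. Then $\Delta K\subseteq R\otimes K$. Choose a functional $f$ supported on $R_1$ with $f(v_i)=\delta_{ir}$. For $a,b\in K$ we have $(\mathrm{id}\otimes f)\Delta(a+bv_r)=b$. Now use induction on $r$. ∎

### 2.2. PBW bases

Let $\Gamma=\mathbb Z^\theta$, with basis $\alpha_1,\dots,\alpha_\theta$, and let $\chi:\Gamma\times\Gamma\to k^\times$ be a bicharacter. Put
$$q(\beta)=\chi(\beta,\beta),\qquad \langle\beta,\gamma\rangle=\chi(\beta,\gamma)\chi(\gamma,\beta).$$
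Let $\Lambda\subseteq k^\times$ be the group generated by the values of $\chi$. It is finitely generated. Functions on $\Gamma$ are applied to words and homogeneous elements through their degrees.

A *pre-Nichols algebra* will mean an $\mathbb N^\theta$-graded Hopf algebra $R$, for the braiding $a\otimes b\mapsto\chi(a,b)\,b\otimes a$, generated by nonzero primitive elements $x_i$ of degree $\alpha_i$. Each one maps onto the *Nichols algebra* $\mathcal B$, which is the only one without nonzero primitive elements of length at least two.

The *Dynkin diagram* has vertices labelled $q(\alpha_i)$, and an edge labelled $\langle\alpha_i,\alpha_j\rangle$ between $i\ne j$ whenever this scalar is not $1$. The $\Gamma$-graded Hilbert series of $\mathcal B$ depends only on the diagram, and is the product of the series of its components [AS1, HS].

Order the letters by $x_1<\dots<x_\theta$, and order words lexicographically. For a Lyndon word $\ell$, let $[\ell]\in R$ be its standard bracketing with respect to $[a,b]=ab-\chi(a,b)ba$.

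**Kharchenko's theorem** ([Kh, Lemma 6, Definitions 6–7, Theorem 2], with the order reversed). *There is a set $L$ of Lyndon words, containing the letters, and there are heights $2\le h_\ell\le\infty$ for $\ell\in L$, with the following properties.*

- **(K1)** *The decreasing products $\prod_{\ell\in L}[\ell]^{n_\ell}$ with $0\le n_\ell<h_\ell$ form a basis of $R$.*
- **(K2)** *If $h_\ell<\infty$, then $q(\ell)$ has finite order $s$, and either $h_\ell=s$ or $h_\ell=sp^j$ with $p=\operatorname{char}k>0$.*
- **(K3)** *Each of the following is a linear combination of products of elements $[u]$ with $u>\ell$: the element $[\ell]$ if $\ell\notin L$; the power $[\ell]^{h_\ell}$ if $\ell\in L$ and $h_\ell<\infty$; the bracket $[[\ell],[\ell']]$ if $\ell<\ell'$.*

Composing the coproduct with the inverse braiding makes the same algebra $R$ a pre-Nichols algebra for
$$\chi'(\beta,\gamma)=\chi(\gamma,\beta)^{-1}.$$
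So the theorem holds both for $\chi$-brackets and for $\chi'$-brackets. We will use both.

The *exponent* $\mathbf n=(n_u)$ of a product of elements $[u]$ counts the occurrences of each $[u]$. Write $\mathbf n\prec\mathbf n'$ if $n_u<n'_u$ for the least $u$ at which they differ. This total order is compatible with addition. Filter each $R_\gamma$ by the spans of the products with exponent $\preceq\mathbf n$. By (K3), the associated graded algebra is a quotient of
$$Q=k\langle y_\ell:\ell\in L\rangle\big/\big(y_\ell y_{\ell'}-\chi(\ell,\ell')y_{\ell'}y_\ell\ (\ell<\ell'),\quad y_\ell^{h_\ell}\big).\tag{2.1}$$
By (K1) it equals $Q$; compare [Kh, §4]. In particular, **if $L$ is finite, then $R$ degenerates to a quantum complete intersection.** The $\chi'$-brackets give an algebra $Q'$ of the same form, with $\chi'$ in place of $\chi$.

### 2.3. Roots and reflections

Put $(N)_t=1+t+\dots+t^{N-1}$ and $(\infty)_t=(1-t)^{-1}$. Let $N_\delta$ be the least $N\ge2$ with $(N)_{q(\delta)}=0$ in $k$, or $\infty$ if there is none. The Hilbert series of $R$ has a unique factorization
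$$\sum_\gamma(\dim R_\gamma)\,t^\gamma=\prod_{0\ne\delta\in\mathbb N^\theta}\big((N_\delta)_{t^\delta}\big)^{m_\delta},\qquad m_\delta\in\mathbb Z.\tag{2.2}$$
By (K1), (K2) and the identity $(ab)_t=(a)_t(b)_{t^a}$, each $\ell\in L$ contributes one factor at $\deg\ell$, and possibly further factors at proper multiples of $\deg\ell$. In characteristic zero it contributes at most two factors. In particular all $m_\delta\ge0$.

The *roots* are the elements of $\Phi=\Phi_+\cup-\Phi_+$, where $\Phi_+=\{\delta:m_\delta>0\}$. Call a vector *indivisible* if its coordinates have greatest common divisor $1$. For either bracket and any numbering of the letters, we have:

- $\deg\ell\in\Phi_+$ for every $\ell\in L$;
- every indivisible positive root is of the form $\deg\ell$;
- if $\Phi$ is finite, then $L$ is finite.

Now let $R=\mathcal B$. The height of $x_i$ is $N_{\alpha_i}$. For $i\ne j$ put
$$c_{ij}=\min\{m\ge0:(m+1)_{q(\alpha_i)}\,(1-q(\alpha_i)^m\langle\alpha_i,\alpha_j\rangle)=0\}\in\mathbb N\cup\{\infty\}.$$
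Then $(\operatorname{ad}x_i)^mx_j\neq0$ exactly when $m\le c_{ij}$ [Ro, HS]. If $x_i<x_j$, this element is $[x_i^mx_j]$, and no product of greater brackets has the same degree. Hence
$$\alpha_j+m\alpha_i\in\Phi_+\qquad(0\le m\le c_{ij}).\tag{2.3}$$
In particular, $\alpha_i+\alpha_j$ is a root when $i$ and $j$ are adjacent.

Fix $i$ and suppose that all $c_{ij}$ are finite. The *reflected basis* of $\Gamma$ is $\alpha_i'=-\alpha_i$, $\alpha'_j=\alpha_j+c_{ij}\alpha_i$. Let $\mathcal B'$ be the Nichols algebra for $\chi$ with generators $x'_j$ of these degrees. By the reflection theorem ([He1]; [AHS] over any field), there is a $\Gamma$-graded space $K$ with
$$\mathcal B\cong K\otimes\mathcal B(kx_i),\qquad \mathcal B'\cong K\otimes\mathcal B(kx_i').$$
So the positive roots of $\mathcal B'$ are $(\Phi_+\setminus\{\alpha_i\})\cup\{-\alpha_i\}$, and $\Phi$ is unchanged.

**Lemma 2.3.** *Suppose $\operatorname{GKdim}\mathcal B<\infty$, and fix a norm on $\Gamma\otimes\mathbb R$. Then:*

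- **(S1)** *the number of roots of norm at most $n$ is $O(\log n)$;*
- **(S2)** *$N_\delta<\infty$ for all but finitely many roots $\delta$.*

*Proof.* Say $\dim\mathcal B_{\le n}=O(n^D)$. If there are $r$ positive roots of total degree at most $n$, then (2.2) gives $2^r\le\dim\mathcal B_{\le rn}=O((rn)^D)$. So $r=O(\log n)$. If $r$ positive roots have $N_\delta=\infty$, then (2.2) gives $r\le D$. ∎

By (S1) and (2.3), all $c_{ij}$ are then finite. Since $\Phi$ is unchanged by reflection, we can reflect indefinitely. We call the resulting ordered bases of $\Gamma$ *simple systems*. Each consists of roots, and every root is a nonnegative or a nonpositive combination of its elements.

## 3. Twisted traces

In this section $R$ is any pre-Nichols algebra. Let $w:\Gamma\to k^\times$ be a character with $w(\gamma)=1$. A *$w$-trace of degree $\gamma$* is a linear form $\tau$ on $R_\gamma$ such that
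$$\tau(ab)=w(a)\,\tau(ba)$$
for all homogeneous $a,b$ whose degrees add up to $\gamma$.

Let $\tau\ne0$. Its *leading exponent* is the least $\mathbf n$ for which $\tau$ is nonzero on the corresponding term of the PBW filtration. Then $\tau$ induces a $w$-trace on $Q$, supported on the nonzero monomial $y^{\mathbf n}$.

**Lemma 3.1.** *If $\ell$ occurs in the leading exponent of a nonzero $w$-trace, then $w(\ell)\in\Lambda$. If the leading exponent is that of $y_\ell y_{\ell'}$ with $\ell<\ell'$, then $w(\ell)=\chi(\ell,\ell')$. The same statements hold for $Q'$, with $\chi'$ in place of $\chi$.*

*Proof.* Remove one factor $y_\ell$ from $y^{\mathbf n}$ to get a monomial $z$. By (2.1), $y_\ell z=\lambda zy_\ell$ with $\lambda\in\Lambda$. The induced trace is nonzero on $zy_\ell$, so $w(\ell)=\lambda$. If $z=y_{\ell'}$ with $\ell<\ell'$, then $\lambda=\chi(\ell,\ell')$. ∎

**Lemma 3.2.** *Let $\beta$ be an indivisible positive root. For every character $w$ with $w(\beta)=1$, there is a nonzero $w$-trace of degree $\beta$.*

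*Proof.* Extend $\beta$ to a basis $\beta,\gamma_2,\dots,\gamma_\theta$ of $\Gamma$. The traces form the kernel of a matrix of Laurent polynomials in the $w(\gamma_i)$. Rank can only drop under specialization. So we may extend scalars and take the $w(\gamma_i)$ to be independent indeterminates. Then $w(\delta)$ is transcendental over $k$ unless $\delta\in\mathbb Z\beta$.

We use Connes' cyclic complex [Lo, Ch. 2] in its twisted form [KMT]. Let $A$ be $R$ or $Q$, with augmentation ideal $A^+$. Put $C_n=((A^+)^{\otimes(n+1)})_\beta$ and
$$\begin{aligned}
b'(a_0\otimes\dots\otimes a_n)&=\textstyle\sum_{i<n}(-1)^i\,a_0\otimes\dots\otimes a_ia_{i+1}\otimes\dots\otimes a_n,\\
b(a_0\otimes\dots\otimes a_n)&=b'(a_0\otimes\dots\otimes a_n)+(-1)^nw(a_n)^{-1}a_na_0\otimes a_1\otimes\dots\otimes a_{n-1},\\
\rho(a_0\otimes\dots\otimes a_n)&=(-1)^nw(a_n)^{-1}a_n\otimes a_0\otimes\dots\otimes a_{n-1}.
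\end{aligned}$$
Then $\rho^{n+1}=1$ and $b(1-\rho)=(1-\rho)b'$. Let $C^\lambda(A)=C/(1-\rho)C$, with differential $b$. The dual of $H_0(C^\lambda(R))$ is the space of $w$-traces of degree $\beta$.

Because $\beta$ is indivisible, no sequence of degrees with sum $\beta$ is fixed by a nontrivial rotation. Hence $C_n$ is a free module over the group algebra of $\mathbb Z/(n+1)$. This has two consequences, in any characteristic.

First, the PBW filtration induces a finite filtration on $C^\lambda(R)$ whose associated graded complex is $C^\lambda(Q)$.

Second, the sequence of complexes
$$0\to C^\lambda\xrightarrow{\ 1+\rho+\dots+\rho^n\ }(C,b')\xrightarrow{\ 1-\rho\ }(C,b)\to C^\lambda\to0$$
is exact. The cone of $1-\rho$ is the degree-$\beta$ part of the normalized $w$-twisted Hochschild complex of $A$. We therefore have Connes' exact sequence
$$\cdots\to HH_n\to H_n(C^\lambda)\to H_{n-2}(C^\lambda)\to HH_{n-1}\to\cdots.\tag{3.1}$$

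For $A=Q$, all these complexes split according to the total exponent $\mathbf n$, where $\sum n_\ell\deg\ell=\beta$. If $\mathbf n$ consists of a single word of degree $\beta$, the corresponding summand of $C^\lambda(Q)$ is one-dimensional and lies in homological degree $0$. There are $m_\beta>0$ such summands. We claim that all other summands are acyclic. The spectral sequence of the filtration then gives $\dim H_0(C^\lambda(R))=m_\beta$, which proves the lemma.

Any other $\mathbf n$ involves a word $\ell_0$ with $\deg\ell_0\notin\mathbb Z\beta$. By (3.1), it suffices to show that $HH_*$ vanishes in exponent $\mathbf n$.

The algebra $Q$ is the commutative algebra $P=\bigotimes_\ell k[y_\ell]/(y_\ell^{h_\ell})$ with the twisted product $\sigma(a,b)ab$, for a $\Lambda$-valued bicharacter $\sigma$ on exponents. Multiply each $a_0\otimes\dots\otimes a_n$ by $\prod_{i<j}\sigma(a_i,a_j)$. This identifies, in exponent $\mathbf n$, the $w$-twisted Hochschild complex of $Q$ with the $\tilde w$-twisted complex of $P$, where
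$$\tilde w(a)=w(a)\,\sigma(\mathbf n,a)\,\sigma(a,\mathbf n)^{-1}.$$
By the Künneth formula, the homology for $P$ is the tensor product of the homologies for its one-variable factors.

For $k[y]/(y^h)$ twisted by a scalar $s$, the standard periodic resolution gives a complex whose maps are, up to units, alternately multiplication by $(1-s)y$ and by $(h)_s\,y^{h-1}$. If $h=\infty$, there is only the first map. When $s$ is not a root of unity, the homology therefore vanishes in positive $y$-degree. This applies to $y=y_{\ell_0}$, because $\tilde w(y_{\ell_0})$ is transcendental over $k$. As $n_{\ell_0}>0$, the claim follows. ∎

The next proposition replaces the root strings of Lie theory.

**Proposition 3.3.** *Let $\alpha=\alpha_1$, and suppose that $x_1$ has finite height $N$. Let $\beta\ne\alpha$ be an indivisible positive root with $\langle\alpha,\beta\rangle\ne1$. Let $w$ be a character with*
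$$w(\beta)=1,\qquad w(\alpha)=\chi(\alpha,\alpha+\beta).$$
*Then there are an integer $m$ with $|m|\le N$ and roots $\delta_1,\dots,\delta_r\in\Phi_+\setminus\mathbb Z\alpha$ such that*
$$\beta+m\alpha=\delta_1+\dots+\delta_r,\qquad w(\delta_j)\in\Lambda\text{ for all }j,\qquad(\delta_1,\dots,\delta_r)\ne(\beta).$$

*Proof.* Suppose not. Consider a nonzero trace of degree $\beta$ or $\beta+\alpha$, for a character congruent to $w$ modulo $\Lambda$. List the degrees of the words other than $x_1$ in its leading exponent, with multiplicity. The letter $x_1$ occurs fewer than $N$ times. So by Lemma 3.1 and our supposition, this list must be $(\beta)$. This holds for either bracket.

Let $\tau$ be a nonzero $w$-trace of degree $\beta$, given by Lemma 3.2. Applying the first paragraph with $\chi$-brackets, we get $\tau([\ell])\ne0$ for some $\ell\in L$ of degree $\beta$.

Let $\partial=(\mathrm{id}\otimes x_1^*)\Delta$. It satisfies
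$$\partial x_i=\delta_{i1},\qquad\partial(ab)=\chi(\alpha,b)\,\partial(a)\,b+a\,\partial(b).$$
If $\partial b=0$, then $\partial(x_1b-\chi(\alpha,b)bx_1)=0$. The least letter $x_1$ is never the right factor in a standard factorization. By induction, $\partial[u]=0$ for every Lyndon word $u\ne x_1$. Thus the form $\tau'=\tau\circ\partial$ on $R_{\beta+\alpha}$ satisfies
$$\tau'([\ell]x_1)=\tau([\ell])\ne0.$$

Let the degrees of $a$ and $b$ add up to $\beta+\alpha$. Then $\chi(\alpha,b)w(\alpha)^{-1}=\chi(\alpha,a)^{-1}$, so
$$\begin{aligned}
\tau'(ab)&=\chi(\alpha,b)\,w(a)w(\alpha)^{-1}\tau(b\,\partial a)+w(a)\,\tau(\partial b\cdot a)\\
&=w(a)\chi(\alpha,a)^{-1}\big(\tau(b\,\partial a)+\chi(\alpha,a)\,\tau(\partial b\cdot a)\big)\\
&=w(a)\chi(\alpha,a)^{-1}\,\tau'(ba).
\end{aligned}$$
Hence $\tau'$ is a nonzero $w'$-trace for $w'=w\cdot\chi(\alpha,-)^{-1}$, and $w'(\alpha)=\chi(\alpha,\beta)$.

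Now apply the first paragraph to $\tau'$, this time with $\chi'$-brackets. Its leading exponent consists of $x_1$ and one word of degree $\beta$. Lemma 3.1 gives $w'(\alpha)=\chi'(\alpha,\beta)=\chi(\beta,\alpha)^{-1}$. Therefore $\langle\alpha,\beta\rangle=1$, a contradiction. ∎

## 4. Proof of Theorem B

If $\Phi$ is finite, then $L$ is finite. If $L$ is finite, then $\operatorname{GKdim}\mathcal B<\infty$ by Lemma 2.1. It remains to show that finite GK-dimension forces $\Phi$ to be finite.

Assume that $\operatorname{GKdim}\mathcal B<\infty$ and that $\Phi$ is infinite. We may assume that the diagram is connected, and then $\theta\ge2$. Extending scalars, we may also assume that $k$ has infinite transcendence degree over the subfield generated by $\Lambda$.

**Step 1: there is $M\in GL(\Gamma)$ of infinite order preserving $\Phi$ and $q$.**

Suppose a simple system makes exactly $s$ elements of $\Phi_+$ negative. Some element of $\Phi_+$ is still positive, so the system contains an element of $\Phi_+$. Reflecting there increases $s$ by one. Hence there are infinitely many simple systems.

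If $N_\delta<\infty$, then $q(\delta)$ lies in the finite torsion subgroup $\Lambda_{\rm tor}$. So by (S2), $q$ takes finitely many values on $\Phi$. If $\beta,\gamma$ are adjacent in a simple system, then $\beta+\gamma\in\Phi$ and $\langle\beta,\gamma\rangle=q(\beta+\gamma)q(\beta)^{-1}q(\gamma)^{-1}$. Thus only finitely many labelled diagrams occur, and infinitely many simple systems share one.

A linear map between two simple systems with the same labelled diagram preserves $q$. It also preserves $\Phi$, since (2.2) depends only on the diagram. So the subgroup of $GL(\Gamma)$ preserving $\Phi$ and $q$ is infinite. It has an element $M$ of infinite order, because $GL_\theta(\mathbb Z)$ is virtually torsion-free.

**Step 2: choice of two roots.**

Some $\alpha_i$ has infinite $M$-orbit. Renumber so that it is $\alpha=\alpha_1$. By (S2), $N:=N_\alpha$ is finite.

There is an indivisible root $\beta$ with infinite orbit and $\langle\alpha,\beta\rangle\ne1$. To see this, let $\alpha_j$ be adjacent to $\alpha$. If $\alpha_j$ has infinite orbit, take $\beta=\alpha_j$. Otherwise both $\alpha$ and $\alpha+\alpha_j$ have infinite orbits. Their pairings with $\alpha$ differ, so one of them works.

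Since $\Lambda$ is finitely generated, there is $s\ge1$ such that $\langle\alpha,\beta\rangle$ is not an $s$-th power in $\Lambda$. Replace $M$ by a power congruent to the identity modulo $s$. Then $\langle\alpha,M^n\beta\rangle\ne1$ for all $n$. Moving $\beta$ along its orbit, we may assume $\beta\ne\pm\alpha$.

For $\gamma\in\Gamma$, let $b(\gamma)$ be the greatest common divisor of its coordinates other than the first. In characteristic $p>0$, let $p^e$ be the exact power of $p$ dividing $b(\beta)$, and replace $M$ by a power congruent to the identity modulo $p^{e+1}$. Then $p^e$ is the exact power of $p$ dividing each $b(M^n\beta)$. In characteristic zero, read $p^e$ as $1$. Put
$$C=p^e\,|\Lambda_{\rm tor}|,\qquad \beta_n=\pm M^n\beta\in\Phi_+ .$$

**Step 3: where the roots lie.**

Let $\pi^+$ and $\pi^-$ be the spectral projections of $M$ on $\Gamma\otimes\mathbb R$ for the eigenvalues of modulus $>1$ and $<1$ respectively. Both vanish on vectors with finite orbit.

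We claim that neither vanishes on a root $\delta$ with infinite orbit. The minimal polynomial of $M$ on $\delta$ is a monic integer polynomial with constant term $\pm1$. If $\pi^+\delta=0$ or $\pi^-\delta=0$, all its zeros must therefore have modulus $1$. Then $|M^n\delta|=O(n^\theta)$, which contradicts (S1). In particular,
$$\pi^-\alpha\ne0,\qquad\text{and}\qquad|\pi^+\beta_n|\to\infty,\quad\pi^-\beta_n\to0\quad(n\to+\infty).\tag{4.1}$$

Each infinite orbit has at least $\log n/\log\|M\|-O(1)$ elements of norm at most $n$. By (S1), $\Phi$ contains only finitely many infinite orbits. Along each of them, $\pi^-$ tends to $0$ in the forward direction and $\pi^+$ tends to $0$ in the backward direction. Put $\varepsilon=|\pi^-\alpha|/(2C)$. It follows that there is a constant $K$ such that
$$\delta\in\Phi,\quad|\pi^-\delta|\ge\varepsilon\quad\Longrightarrow\quad|\pi^+\delta|\le K.\tag{4.2}$$

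**Step 4: choice of a character.**

Fix $n$ large, so that $\beta_n\ne\alpha$. We construct a character $w$ with $w(\beta_n)=1$ and $w(\alpha)=\chi(\alpha,\alpha+\beta_n)$, such that
$$w(\delta)\in\Lambda\quad\Longrightarrow\quad\delta\in\tfrac1C(\mathbb Z\alpha+\mathbb Z\beta_n).\tag{4.3}$$

Write $\beta_n=a\alpha+b\gamma$, where $b=b(\beta_n)>0$ and $\gamma$ is indivisible with first coordinate $0$. Extend $\alpha,\gamma$ to a basis of $\Gamma$. Give the remaining basis vectors values that are algebraically independent over the field generated by $\Lambda$. We must choose $\zeta=w(\gamma)$ with $\zeta^b=w(\alpha)^{-a}$.

The solutions form a coset of the group of $b$-th roots of unity, which is cyclic of order $b/p^e$. Their image in $k^\times/\Lambda$ is a coset, consisting of torsion elements, of a cyclic group of some order $b'$. Here $b/b'$ divides $C$.

Such a coset contains an element of order divisible by $b'$. Indeed, let $l^v$ be the exact power of a prime $l$ dividing $b'$. If the $l$-primary part of a given element has order less than $l^v$, multiply it by an element of order $l^v$ in the cyclic group. Do this for each $l$.

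Choose $\zeta$ to represent such an element. If $w(\delta)\in\Lambda$, then $\delta=x\alpha+y\gamma$ with $b'\mid y$. Hence $\delta=\frac yb\beta_n+(x-\frac{ay}b)\alpha$, with $\frac yb\in\frac1C\mathbb Z$. This proves (4.3).

**Step 5: the contradiction.**

Proposition 3.3 and (4.3) give positive roots $\delta_j\notin\mathbb Z\alpha$ with
$$\beta_n+m\alpha=\sum_{j=1}^r\delta_j,\qquad\delta_j=u_j\beta_n+v_j\alpha,\qquad u_j,v_j\in\tfrac1C\mathbb Z,\qquad|m|\le N.$$
Here $u_j>0$ and $\sum u_j=1$, so $r\le C$. Also $\sum v_j=m$.

The set $J=\{j:v_j\ne0\}$ is nonempty. Otherwise the indivisibility of $\beta_n$ would force $(\delta_1,\dots,\delta_r)=(\beta_n)$.

Take $n$ so large that $|\pi^-\beta_n|\le\varepsilon$. For $j\in J$ we get $|\pi^-\delta_j|\ge2\varepsilon-\varepsilon=\varepsilon$, so $|\pi^+\delta_j|\le K$ by (4.2). Summing over $J$,
$$\Big|\Big(\sum_{j\in J}u_j\Big)\pi^+\beta_n+m\,\pi^+\alpha\Big|\le CK.$$
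Since $\sum_{j\in J}u_j\ge1/C$, this bounds $|\pi^+\beta_n|$ independently of $n$, contradicting (4.1). ∎

## 5. Proof of Theorem C

**Lemma 5.1.** *If a Nichols algebra of diagonal type has finitely many roots, then every vertex of its diagram has at most six neighbours.*

*Proof.* We first recall why the cone spanned by $\Phi_+\cap U$ is simplicial for every subspace $U\subseteq\Gamma\otimes\mathbb R$; compare [CH]. Let $f=f_0+\eta f_1$, where the linear form $f_0$ vanishes on $U$ and on no root outside $U$, the form $f_1$ is positive on $\Phi_+$, and $\eta>0$ is small. Reflecting at a simple root with $f<0$ reduces the number of positive roots with $f<0$. So we reach a simple system whose positive roots are exactly those with $f>0$. On this system $f_0\ge0$. Hence its members lying in $U$ span the same cone as $\Phi_+\cap U$.

The diagram contains no $4$-cycle $1,2,3,4$, with or without chords. If it did, take
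$$U=\Big\{\sum_{i=1}^4a_i\alpha_i:\ a_1+a_3=a_2+a_4\Big\}.$$
Its intersection with the positive orthant is a three-dimensional cone with four extreme rays. They are spanned by the roots $\alpha_1+\alpha_2$, $\alpha_2+\alpha_3$, $\alpha_3+\alpha_4$ and $\alpha_4+\alpha_1$. This contradicts simpliciality.

Next, no vertex $0$ has four pairwise nonadjacent neighbours $1,2,3,4$. If one did, put $c_i=c_{i0}\ge1$ and take
$$U=\Big\{\sum_{i=0}^4a_i\alpha_i:\ \frac{a_1}{c_1}+\frac{a_2}{c_2}=a_0=\frac{a_3}{c_3}+\frac{a_4}{c_4}\Big\}.$$
Its intersection with the positive orthant is again three-dimensional with four extreme rays. They are spanned by $\alpha_0+c_i\alpha_i+c_j\alpha_j$, for $i\in\{1,2\}$ and $j\in\{3,4\}$. Reflection at $i$ changes neither $\alpha_j$ nor $c_{j0}$, so these vectors are roots by (2.3). This is the same contradiction.

Since there are no $4$-cycles, the neighbours of a vertex span a disjoint union of edges and points. Any seven of them would include four pairwise nonadjacent ones. ∎

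Let $R$ be as in Theorem C. Degenerations preserve the Hilbert series, so every affine algebra constructed below has finite GK-dimension. The idea of degenerating repeatedly towards a Nichols algebra goes back to Andruskiewitsch and Schneider; compare also the "core" of [AHV]. The point here is to get by with finitely many steps.

**Step 1: reduction to a pre-Nichols algebra.**

Filtering by the powers of $R^+$, we may assume that $R$ is generated by a finite-dimensional Yetter–Drinfeld module $V$ of primitive elements, and is also graded by length. The group is abelian. So $V$ has a basis $x_1,\dots,x_\theta$, homogeneous for the degree and for the group grading, such that each span $\langle x_1,\dots,x_i\rangle$ is stable under the group.

Order $\Gamma=\mathbb Z^\theta$ lexicographically, with $\alpha_1<\dots<\alpha_\theta$. Filter $R$ by the spans of the words of multidegree at most $\gamma$. This is a bialgebra filtration by Yetter–Drinfeld submodules, and the group acts diagonally on the associated graded algebra.

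We may therefore assume that $R$ is a pre-Nichols algebra for a bicharacter $\chi$ on $\Gamma$. Put
$$\Gamma_0=\{\gamma\in\Gamma:\langle\gamma,\alpha_i\rangle=1\text{ for all }i\}.$$

**Step 2: enlargements.**

Suppose $R$ is a pre-Nichols algebra on a finite set of generators $X$, whose members have degrees in $\Gamma$, with braiding given by $\chi$. Let $y\ne0$ be a primitive element of length at least two, homogeneous in each generator.

Filter $R$ by the powers of $k+kX+ky$, and then pass to a multigraded algebra as in Step 1. The result is a pre-Nichols algebra on $X\cup\{y\}$. It is a Hopf degeneration of $R$, with the same $\Gamma$-graded Hilbert series. We call it an *enlargement*.

After any sequence of enlargements, the Nichols algebra $\mathcal B(X)$ on the current generators is a quotient of the current algebra. It has finitely many roots by Theorem B. A generator with degree outside $\Gamma_0$ is equal or adjacent to one of $x_1,\dots,x_\theta$. By Lemma 5.1 there are at most $7\theta$ such generators.

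Choose a sequence of enlargements that maximizes their number, and call their set $X_1$. From now on, even after further enlargements,

$$\text{every nonzero homogeneous primitive element of length }\ge2\text{ has degree in }\Gamma_0.\tag{5.1}$$

By Theorem B and Lemma 2.1, the connected graded algebra $\mathcal B(X_1)$ is noetherian, and hence finitely presented. Let $n_0$ bound the total $\Gamma$-degrees of its defining relations. Continue to enlarge by primitive elements of total $\Gamma$-degree at most $n_0$ for as long as possible. This process stops, since the generators are linearly independent and $\dim R_{\le n_0}$ is finite and fixed.

Call the result $R$ again, with generators $X=X_1\sqcup X_0$. A nonzero element of least degree in the kernel of $R\to\mathcal B(X)$ is primitive. So this map is injective in degrees at most $n_0$. Hence the subalgebra of $R$ generated by $X_1$ satisfies the defining relations of $\mathcal B(X_1)$, and equals $\mathcal B(X_1)$.

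**Step 3: splitting.**

Let $S$ be the subalgebra generated by $X_0$. For $x\in X_1$ and $y\in X_0$ we have $\langle x,y\rangle=1$, so $[x,y]$ is primitive. Its degree is outside $\Gamma_0$, so it vanishes by (5.1). Thus multiplication
$$\mathcal B(X_1)\otimes S\to R$$
is surjective. It is also injective, because the multigraded component of $\Delta(ab)$ in $\mathcal B(X_1)\otimes S$ is $a\otimes b$. So $R$ is the $\chi$-twisted tensor product of these two algebras.

The braiding on $S$ is symmetric. So brackets of homogeneous primitive elements are primitive, and
$$[[a,b],c]=[a,[b,c]]-\chi(a,b)[b,[a,c]].$$
Put $\mathfrak g_1=kX_0$ and $\mathfrak g_{n+1}=[\mathfrak g_1,\mathfrak g_n]$. By this identity, every bracketed word of length $n$ lies in $\mathfrak g_n$.

Suppose that all $\mathfrak g_n$ are nonzero. Choose a nonzero homogeneous element in each of $\mathfrak g_1,\dots,\mathfrak g_n$. Lemma 2.2 then gives $2^n$ independent elements of length at most $n^2$, which is impossible for large $n$. So $\mathfrak g_n=0$ for all large $n$, and the set $L$ for $S$ is finite.

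Both $\mathcal B(X_1)$ and $S$ now degenerate to quantum complete intersections, through filtrations by $\Gamma$-graded subspaces. Therefore so does their twisted tensor product $R$.

**Step 4: characteristic zero.**

In characteristic zero each PBW generator contributes at most two factors to (2.2). So the $\Gamma$-graded Hilbert series of $R$ has finitely many factors. Any iterated enlargement has the same series, and each of its generators contributes a factor. Hence only finitely many further enlargements are possible. The last one is a Nichols algebra, and it has finitely many roots by Theorem B. ∎

**Corollary 5.2.** *Let $R$ be as in Theorem C, with $\operatorname{char}k=0$. Then the terms $R_{(n)}$ of its coradical filtration have finite, polynomially bounded dimensions. In particular, its space of primitive elements is finite-dimensional.*

*Proof.* The space $R_{(n)}$ is the kernel of the iterated coproduct $R\to(R/k)^{\otimes(n+1)}$. Its dimension cannot decrease under a Hopf degeneration. For a Nichols algebra, the coradical filtration is the filtration by length. ∎

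## 6. Proof of Theorem A

We use the following standard fact [Mo1, §§5.1, 5.3]. If $C$ is a subcoalgebra of $H$, with set of group-likes $G(C)$, then $C^n$ is a subcoalgebra with group-likes $G(C)^n$.

**(i) implies (ii).** Choose a finite-dimensional subcoalgebra $C\ni1$ that generates $H$, with coradical filtration $(C_i)$. Then $G(C)$ generates $G$ as a monoid. Since $kG\subseteq H$, Gromov's theorem shows that $G$ is virtually nilpotent. Put
$$F_nH=\sum_{i_1+\dots+i_s\le n}C_{i_1}\cdots C_{i_s}.$$
This is an exhaustive bialgebra filtration with $F_0H=kG$. Hence $A=\operatorname{gr}_FH$ is a biproduct $R\#kG$, where $R$ is a connected graded Hopf algebra in Yetter–Drinfeld modules over $G$. By construction $A$ is affine. Also $\operatorname{GKdim}A\le\operatorname{GKdim}H$ by [KL, Lemma 6.5].

*The algebra $R$ is affine.* Choose generators of $A$ consisting of a finite symmetric generating set of $G$ and a finite set $U$ of $G$-homogeneous elements of $R^+$. The conjugates of $U$ generate $R$, so they span $V=R^+/(R^+)^2$.

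Suppose $\dim V=\infty$. Then the subspaces of $V$ spanned by $\{gug^{-1}:u\in U,\ |g|\le n\}$ increase strictly with $n$. So $n$ of these conjugates are independent in $V$. Apply Lemma 2.2 to $\bigoplus_m(R^+)^m/(R^+)^{m+1}$. It yields $2^n$ independent elements of $A$ of length at most $n(2n+1)$, which is impossible. Hence $\dim V<\infty$, and $R$ is affine.

*The support of $R$ lies in an abelian subgroup.* Each $R_n$ is now a finite-dimensional Yetter–Drinfeld module. So its support lies in the subgroup $FC(G)$ of elements with finitely many conjugates.

The support also lies in $G_0$. Indeed, by [Mo2], $H$ is a direct sum of subcoalgebras whose sets of group-likes are the cosets of $G_0$. Each subcoalgebra $F_nH$ splits accordingly, and hence so does $A$. Let $\pi:A\to kG$ be the projection. A nonzero $r\in R$ of $G$-degree $g$ satisfies $(\pi\otimes\mathrm{id}\otimes\pi)\Delta^2r=g\otimes r\otimes1$. So $g$ and $1$ lie in the same summand.

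The group $G_f=G_0\cap FC(G)$ is abelian by $(*)$, because a torsion-free group with finite conjugacy classes is abelian [Pa, §4.1]. Theorem C, applied to $R$ over $G_f$, gives (ii).

**(ii) implies (i) and (a).** By Lemma 2.1, $R$ is affine and noetherian. The group $G$ is polycyclic-by-finite, so $A=R\#kG$ is affine and noetherian [MR, 1.5.12]. Hence so is $H$ [MR, 1.6.9].

Balls of radius $n$ in $G$ have size $\asymp n^{e(G)}$, and $e(G)$ is an integer by the Bass–Guivarc'h formula [KL, Ch. 11]. Multiplying $R_{\le n}$ by such a ball gives
$$\operatorname{GKdim}H\ge\operatorname{GKdim}A\ge d+e(G).$$

For the upper bound (compare [Zh, Theorem 5.4]), let $C\ni1$ be a finite-dimensional subcoalgebra, say $C\subseteq F_cH$. Then $D=\operatorname{gr}_F(C^n)$ is a graded subcoalgebra of $R_{\le cn}\otimes kG$, and its degree-zero part $D_0$ is spanned by $G(C)^n$. Applying $(\mathrm{id}\otimes\pi)\Delta$ shows that $D\subseteq R_{\le cn}\otimes D_0$. Hence
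$$\dim C^n\le\dim R_{\le cn}\cdot|G(C)^n|=O(n^{d+e(G)}).$$

**Proof of (b).** Put $h=h(G)$, and let $G_1$ be a poly-(infinite cyclic) normal subgroup of finite index. The algebra $A_1=R\#kG_1$ arises from $R$ by $h$ skew Laurent extensions. By Lemma 2.1, [Ek] and localization, it is Auslander–Gorenstein of injective dimension at most $d+h$. The same holds for $A$, because $\operatorname{Ext}^i_A(-,A)\cong\operatorname{Ext}^i_{A_1}(-,A_1)$. It then holds for $H$ by [Bj].

Now consider the spectral sequence
$$H^i\big(G,\operatorname{Ext}^j_R(k,A)\big)\Longrightarrow\operatorname{Ext}_A^{i+j}(k,A).$$
Since $R$ is noetherian, $\operatorname{Ext}_R^j(k,A)=\bigoplus_{g\in G}\operatorname{Ext}^j_R(k,Rg)$. This vanishes for $j\ne d$. For $j=d$ it is a sum of lines permuted simply transitively by $G$, so it is isomorphic to $kG$.

Moreover $H^i(G,kG)\cong H^i(G_1,kG_1)$, which by Poincaré duality is one-dimensional for $i=h$ and zero otherwise. Thus $\operatorname{Ext}^*_A(k,A)$ is one-dimensional and lies in degree $d+h$. The spectral sequence of the filtration $F$ gives the same for $\operatorname{Ext}^*_H(k,H)$. The argument for right modules is identical. This proves (b).

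**Proof of (c).** Let $(H_n)$ be the coradical filtration, with associated graded algebra $E\#kG$, so that $E$ is the diagram. Then $H_n$ is a free right $kG$-module of rank $\dim E_{\le n}$.

On the other hand, $D=\operatorname{gr}_FH_n$ is a graded subcoalgebra and a right $kG$-submodule of $A$. By the fundamental theorem of Hopf modules, $D=(D\cap R)\otimes kG$. So the rank of $H_n$ also equals $\dim(D\cap R)$.

The iterated coproduct sends $H_n$ to zero in $(H/kG)^{\otimes(n+1)}$. Hence it sends $D$ to zero in $(A/kG)^{\otimes(n+1)}$. Applying the coalgebra map $\mathrm{id}\otimes\epsilon:A\to R$ gives $D\cap R\subseteq R_{(n)}$. By Corollary 5.2, $\dim E_{\le n}$ is finite and polynomially bounded.

The argument used above for $R$ now shows that $E$ is supported in $G_f$. Since $E$ is coradically graded, its graded dual $E^*$ is generated in degree one. So $E^*$ satisfies the hypotheses of Theorem C. By Corollary 5.2, its space of primitive elements is finite-dimensional. That space is the graded dual of $E^+/(E^+)^2$. Hence $E$ is affine.

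**Integrality for non-affine $H$.** Every finite subset of $H$ lies in a finite-dimensional subcoalgebra $C$. The subalgebra generated by $C$ and $G(C)^{-1}$ is a bialgebra whose coradical is a group algebra. So it is an affine Hopf subalgebra [Mo1, 5.2.10], and it inherits $(*)$. By (a), its GK-dimension lies in $\mathbb N\cup\{\infty\}$. Since $\operatorname{GKdim}H$ is the supremum of these dimensions, it lies there too. ∎

## References

- [AA] N. Andruskiewitsch, I. Angiono, *On Nichols algebras with generic braiding*, in Modules and Comodules, Birkhäuser, 2008.
- [AAH1] N. Andruskiewitsch, I. Angiono, I. Heckenberger, *On finite GK-dimensional Nichols algebras over abelian groups*, Mem. Amer. Math. Soc. 271 (2021).
- [AAH2] N. Andruskiewitsch, I. Angiono, I. Heckenberger, *On finite GK-dimensional Nichols algebras of diagonal type*, Contemp. Math. 728 (2019).
- [AG] I. Angiono, A. García Iglesias, *Finite GK-dimensional Nichols algebras of diagonal type and finite root systems*, arXiv:2212.08169.
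- [AHS] N. Andruskiewitsch, I. Heckenberger, H.-J. Schneider, *The Nichols algebra of a semisimple Yetter–Drinfeld module*, Amer. J. Math. 132 (2010).
- [AHV] N. Andruskiewitsch, I. Heckenberger, L. Vendramin, *On Noetherian pointed Hopf algebras*, arXiv:2608.15856.
- [AS1] N. Andruskiewitsch, H.-J. Schneider, *Pointed Hopf algebras*, MSRI Publ. 43 (2002).
- [AS2] N. Andruskiewitsch, H.-J. Schneider, *A characterization of quantum groups*, J. Reine Angew. Math. 577 (2004).
- [Bj] J.-E. Björk, *The Auslander condition on Noetherian rings*, Lecture Notes in Math. 1404 (1989).
- [Br] K. A. Brown, *Report on AS-Gorenstein Hopf algebras*, arXiv:2605.00774.
- [BGi] K. A. Brown, P. Gilmartin, *Hopf algebras under finiteness conditions*, arXiv:1405.4105.
- [CH] M. Cuntz, I. Heckenberger, *Finite Weyl groupoids of rank three*, Trans. Amer. Math. Soc. 364 (2012).
- [Ek] E. K. Ekström, *The Auslander condition on graded and filtered Noetherian rings*, Lecture Notes in Math. 1404 (1989).
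- [EG] P. Etingof, S. Gelaki, *Quasisymmetric and unipotent tensor categories*, arXiv:0708.1487.
- [He1] I. Heckenberger, *The Weyl groupoid of a Nichols algebra of diagonal type*, Invent. Math. 164 (2006).
- [He2] I. Heckenberger, *Classification of arithmetic root systems*, Adv. Math. 220 (2009).
- [HS] I. Heckenberger, H.-J. Schneider, *Hopf Algebras and Root Systems*, AMS, 2020.
- [Kh] V. K. Kharchenko, *A quantum analog of the Poincaré–Birkhoff–Witt theorem*, Algebra and Logic 38 (1999); arXiv:math/0005101.
- [KL] G. Krause, T. Lenagan, *Growth of Algebras and Gelfand–Kirillov Dimension*, revised ed., AMS, 2000.
- [KMT] J. Kustermans, G. Murphy, L. Tuset, *Differential calculi over quantum groups and twisted cyclic cocycles*, J. Geom. Phys. 44 (2003).
- [Le] T. Levasseur, *Some properties of non-commutative regular graded rings*, Glasgow Math. J. 34 (1992).
- [Lo] J.-L. Loday, *Cyclic Homology*, Springer, 1992.
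- [MR] J. McConnell, J. Robson, *Noncommutative Noetherian Rings*, revised ed., AMS, 2001.
- [Mo1] S. Montgomery, *Hopf Algebras and Their Actions on Rings*, AMS, 1993.
- [Mo2] S. Montgomery, *Indecomposable coalgebras, simple comodules, and pointed Hopf algebras*, Proc. Amer. Math. Soc. 123 (1995).
- [Pa] D. Passman, *The Algebraic Structure of Group Rings*, Wiley, 1977.
- [PP] D. Passman, V. Petrogradsky, *Polycyclic restricted Lie algebras*, Comm. Algebra 29 (2001).
- [Ro] M. Rosso, *Quantum groups and quantum shuffles*, Invent. Math. 133 (1998).
- [WZZ] D.-G. Wang, J. J. Zhang, G. Zhuang, *Connected Hopf algebras of Gelfand–Kirillov dimension four*, arXiv:1302.2270.
- [Zh] G. Zhuang, *Properties of pointed and connected Hopf algebras of finite Gelfand–Kirillov dimension*, arXiv:1202.4121.
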